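\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}

\title{Testing the number of modes by resampling conditionally on the constrained estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding whether a distribution has more than a given number of modes is a basic step in the search for subpopulations. Calibrating such tests is a long-standing problem. Tests with guaranteed level lose a polynomial or logarithmic factor in sensitivity near smooth densities, while the sharper bootstrap calibrations are justified only asymptotically and under regularity conditions. We show that no choice between the two is necessary. Our test uses the maximal distance between the empirical distribution function and its shape-constrained maximum likelihood fit. Bootstrap data are drawn from this fit, conditionally on reproducing it. We prove that this scheme is least favorable in finite samples, so that the test has level $\alpha$ for every sample size and every distribution with at most $k$ modes. We also determine the optimal local detection rate in Kolmogorov distance at every density with at most $k$ modes, without smoothness assumptions. The test attains this rate up to a factor that does not depend on the density, and it has no tuning parameter. The rate is $n^{-1/2}$ at densities with a flat part, $n^{-4/7}$ at a shoulder, $n^{-3/5}$ at regular modes and $(\log n/n)^{2/3}$ at the Laplace density.
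\end{abstract}

\section{Introduction}

Several modes in the distribution of a measurement often point to distinct subpopulations, such as disease subtypes, cell types or species. A density estimate alone cannot establish their presence, because the number of its peaks depends on the amount of smoothing. Formal tests of the hypothesis that a distribution has at most $k$ modes have therefore been in use for decades (Silverman, 1981; Hartigan and Hartigan, 1985; M\"uller and Sawitzki, 1991).

The main difficulty is the critical value. The dip statistic of Hartigan and Hartigan (1985) is the Kolmogorov distance from the empirical distribution to the unimodal class. It has order $n^{-1/2}$ under the uniform distribution, order $n^{-3/5}$ under the normal distribution, and yet another order if the density has a shoulder (Cheng and Hall, 1998, 1999). A critical value that suits one part of the null hypothesis thus has the wrong order of magnitude on another part.

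Work on this calibration problem has taken two directions. The first uses critical values that do not depend on the data. It includes the dip test, which is calibrated at the uniform distribution, and the finite-sample lower confidence bound of Donoho (1988); see also Davies and Kovac (2004). These critical values have order $n^{-1/2}$. The multiscale method of D\"umbgen and Walther (2008) also has a finite-sample guarantee and is much more sensitive, but it pays a logarithmic factor on intervals of small probability. Sequential tests for distributions on the integers were recently given by Wang and Ramdas (2026).

The second direction estimates the critical value. Cheng and Hall (1998) and Hall and York (2001) did so for one mode, and Ameijeiras-Alonso et al.\ (2019) for $k$ modes. The last paper is the closest to ours in purpose. Its level guarantee is asymptotic and concerns a fixed smooth density with exactly $k$ modes, all of whose stationary points are nondegenerate. For the related hypothesis of a monotone density, Fang (2019) obtained pointwise asymptotic level control.

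This leaves the question whether one test can keep its level on the whole null hypothesis and still be as sensitive, near each null distribution, as a test calibrated for that distribution alone. To our knowledge no such test was known, even for $k=1$ and smooth densities.

We answer the question by means of an idea from similarity testing. Lange et al.\ (2025), building on Dette et al.\ (2018), compare competing risks models through a maximum-type distance between cumulative probabilities instead of local rates. They calibrate this distance by simulating from the maximum likelihood estimator constrained to the null hypothesis, which acts as a least favorable model. We use the same two ingredients, with a shape constraint in place of the similarity margin. Their asymptotic justification does not carry over: the constrained estimator is now of Grenander type, and resampling from it is known to be problematic (Sen et al., 2010).

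Our additional step is to admit only those bootstrap samples whose constrained estimator equals the observed one. The constrained estimator then becomes least favorable for every sample size. Conditioning on the active constraints has been used before to test inequalities for normal means (Wollan and Dykstra, 1986; Cox and Shi, 2023). The decomposition on which we rely is a finite-sample counterpart of the excursion decomposition of Brownian motion below its concave majorant (Groeneboom, 1983; Balabdaoui and Pitman, 2011).

Section \ref{sec:2} introduces the setting and the algorithm. Section \ref{sec:3} describes the level and power of the test, together with a matching bound for all competing tests. Section \ref{sec:4} evaluates the detection rate for common shapes, and Section \ref{sec:5} discusses limitations. The formal statements and their proofs are in the Supplementary Material.

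\section{Modeling setting and mode test approach}\label{sec:2}

\subsection{Distributions with at Most $k$ Modes and Their Constrained Estimation}

Let $X_1,\dots,X_n$ be independent with distribution function $F$, and let $F_n$ be their empirical distribution function. For an interval $J$ we write $F(J)$ for its probability and $|J|$ for its length. The supremum norm is denoted by $\|\cdot\|$.

Fix $k\ge1$. Let $\Theta_k$ be the set of all strictly increasing vectors
\[
\theta=(m_1,a_1,m_2,\dots,a_{j-1},m_j),\qquad 1\le j\le k,
\]
and put $a_0=-\infty$ and $a_j=\infty$. The $m_i$ are candidate modes and the $a_i$ are candidate antimodes. We call $(a_{i-1},m_i)$ and $(m_i,a_i]\cap\R$ the two \emph{pieces} belonging to $m_i$. Let $\U(\theta)$ consist of the distribution functions that are convex on each $(a_{i-1},m_i)$, concave on each $(m_i,a_i)$, and continuous except possibly at the $m_i$. The class of distributions with at most $k$ modes and the distance to it are
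\[
\U_k=\bigcup_{\theta\in\Theta_k}\U(\theta),\qquad d_k(F)=\inf_{H\in\U_k}\|F-H\|.
\]
In particular, $d_1(F_n)$ is the dip statistic.

The constrained estimator $\hat F_\theta\in\U(\theta)$ is the greatest convex minorant of $F_n$ on each $[a_{i-1},m_i)\cap\R$ and the least concave majorant of $F_n$ on each $[m_i,a_i]\cap\R$. If no observation equals a candidate mode, its derivative is the maximum likelihood estimator under these monotonicity constraints (Grenander, 1956).

A \emph{block} is a maximal open subinterval of a piece on which $\hat F_\theta$ is linear with positive slope, together with its endpoint farther from the mode of that piece. This endpoint is an observation. Every observation other than the $m_i$ lies in exactly one block, and $\hat F_\theta=F_n$ outside the blocks.

Let a block $B$ contain $N=N_B$ observations. Denote their relative positions, measured from the end nearer to the mode, by $u_1\le\dots\le u_N=1$. Then
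\begin{equation}\label{eq:gap}
n\sup_{x\in B}|F_n(x)-\hat F_\theta(x)|=G_N(u):=\max_{1\le i\le N}(Nu_i-i+1).
\end{equation}
For data in general position, $(u_1,\dots,u_{N-1})$ belongs to
\[
\mathcal P_N=\{u:\ 0<u_1<\dots<u_{N-1}<1,\ u_i>i/N\text{ for all }i<N\}.
\]

\subsection{Resampling Within Blocks}\label{sec:resample}

A sample from $\hat F_\theta$, conditioned to have $\hat F_\theta$ as its constrained estimator, is obtained as follows. Keep the observations at the candidate modes and at the block endpoints. Draw the remaining relative positions uniformly from $\mathcal P_{N_B}$, independently for each block.

To draw uniformly from $\mathcal P_N$, cut $[0,1]$ at $N-1$ independent uniform points into spacings $D_1,\dots,D_N$. Almost surely exactly one cyclic rotation of the spacings makes the first $N-1$ partial sums of the $ND_i-1$ positive, namely the one starting after the smallest partial sum (Spitzer, 1956). By exchangeability, the cut points of the rotated spacings are uniform on $\mathcal P_N$.

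The resulting value of $G_N$ is one plus the range of the partial sums, and this range is invariant under rotation. Read the $D_i$ as the spacings of $N$ uniform points on a circle. It follows that $G_N$ is distributed as
\[
W_N=N\sup_{J\subset[0,1]}\big|U_N(J)-|J|\big|,
\]
where $U_N$ is the empirical distribution of $N$ uniform variables and $J$ ranges over intervals. Thus $W_N/N$ is the statistic of Kuiper (1960). We put $\Psi_N(x)=\Pb(W_N<x)$. Note that $W_1=1$, and that for $N\ge2$ the variable $W_N$ exceeds $1$ and has a continuous distribution.

\subsection{Test for the Number of Modes Based on the Constrained Estimator}

Algorithm 1 defines our test of
\begin{equation}\label{eq:hyp}
H_0:F\in\U_k\quad\text{vs.}\quad H_1:F\notin\U_k .
\end{equation}

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 1} Mode Test via Conditional Constrained Bootstrap
\smallskip\hrule
\begin{description}
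\item[1.] For $\theta\in\Theta_k$, compute $\hat F_\theta$, its blocks, and the distance $\hat d_\theta=\|F_n-\hat F_\theta\|$.
\item[2.] Resample within the blocks as in Section \ref{sec:resample}. Let $F_n^*$ be the empirical distribution function of the result and put $\hat d^*_\theta=\|F_n^*-\hat F_\theta\|$.
\item[3.] Compute the bootstrap p-value
\[
p_\theta=\Pb^*(\hat d^*_\theta\ge\hat d_\theta)=1-\prod_B\Psi_{N_B}(n\hat d_\theta).
\]
If there is no block, set $p_\theta=1$.
\item[4.] Reject $H_0$ in \eqref{eq:hyp} if $p^{(k)}:=\sup_{\theta\in\Theta_k}p_\theta\le\alpha$.
\end{description}
\hrule\medskip

\begin{remark}\label{rem:1}
(a) Theorem \ref{th:level} of the Supplementary Material shows that Algorithm 1 has level $\alpha$ for every $n$. Theorem \ref{th:power} shows that it attains the optimal local detection rate at every null density. By the product formula, the bootstrap samples need not actually be generated. The functions $\Psi_N$ are piecewise polynomial, being ratios of volumes of polytopes. Hence the rejection region is semialgebraic and, in particular, measurable.

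(b) The number $k$ need not be fixed in advance. The sets $\Theta_k$ are nested, so $p^{(k)}$ is nondecreasing in $k$. Consequently $\hat k=\min\{k:p^{(k)}>\alpha\}$ is a lower confidence bound for the number of modes, with coverage at least $1-\alpha$ for every $n$.
\end{remark}

\section{Finite-sample performance}\label{sec:3}

\subsection{Type I error}

By Theorem \ref{th:level},
\[
\sup_{F\in\U_k}\Pb_F(p^{(k)}\le\alpha)\le\alpha\qquad\text{for all }n\text{ and }k,
\]
and the left-hand side tends to $\alpha$ as $n\to\infty$. Flat parts, shoulders, jumps of the density, heavy tails and atoms at the modes are all covered.

The reason can be seen in a single block. Under the null hypothesis and for the true $\theta$, the density decreases away from the mode, whereas the fitted density is constant. The true observations therefore tend to lie closer to the mode than the bootstrap observations, and this makes \eqref{eq:gap} smaller.

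\subsection{Power}

Let $F_0\in\U_k$ have a density $f_0$, and fix an integer $L\ge3$. The alternatives of size $\delta$ near $F_0$ are
\[
\A(F_0,\delta)=\{F\text{ continuous}:\ d_k(F)\ge\delta,\ \|F-F_0\|\le L\delta\}.
\]
Call an interval $I$ \emph{$\delta$-flat} if $\int_I|f_0-\lambda|\le\delta$ for some constant $\lambda\ge0$. Define
\begin{equation}\label{eq:rho}
S(\delta,t)=\sup\sum_j\exp\Big(-\frac{t}{F_0(I_j)}\Big),\qquad
\rho_n(F_0)=\sup\{\delta>0:S(\delta,n\delta^2)>1\}.
\end{equation}
The first supremum is over all finite families of disjoint $\delta$-flat intervals, and intervals of probability zero contribute nothing. Informally, the $\delta$-flat intervals are the places where a perturbation of order $\delta$ can create new modes. The sum at $t=n\delta^2$ measures how often noise imitates such a perturbation.

Theorem \ref{th:power} identifies $\rho_n(F_0)$ as the detection boundary. Given $\beta\in(0,1)$, there are constants $c,C>0$ depending only on $k,L,\alpha,\beta$ with the following properties.
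\begin{itemize}
\item If $\delta>C\rho_n(F_0)$, Algorithm 1 has power at least $1-\beta$ on all of $\A(F_0,\delta)$.
\item If $\delta\le c\rho_n(F_0)$, every test with level $\alpha$ at $F_0$ has power at most $\alpha+\beta$ somewhere on $\A(F_0,\delta)$.
\end{itemize}
The first statement holds for all $n$. The second requires $n\rho_n(F_0)\ge48(k+1)\log n$, which is true for every $F_0$ once $n$ is large.

The competing test in the second statement may know $F_0$, and it need not keep its level anywhere else. Validity on the whole null hypothesis and ignorance of $F_0$ therefore cost only a constant factor together. Bounds of this local kind are known for simple null hypotheses (Balakrishnan and Wasserman, 2019; Kotekal et al., 2024). Partitions into nearly flat intervals also govern the risk of the Grenander estimator (Birg\'e, 1989).

\section{Application: Detection Rates for Common Density Shapes}\label{sec:4}

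Theorem \ref{th:rates} evaluates \eqref{eq:rho} and yields Table \ref{tab:rates}. For every null density the rate lies between the first and the last row. Algorithm 1 attains all these rates without being told which case holds.

\begin{table}[ht]
\centering
\caption{Order of the optimal local detection rate. The precise conditions are those of Theorem \ref{th:rates}.}\label{tab:rates}
\medskip
\begin{tabular}{lll}
\toprule
Flattest feature of $f_0$ & Example & $\rho_n(F_0)$\\
\midrule
Constant on an interval & uniform & $n^{-1/2}$\\
Stationary point of order $\gamma>1$ & $f_0(x)\propto e^{-|x|^\gamma}$ & $n^{-(\gamma+1)/(2\gamma+1)}$\\
Shoulder ($\gamma=3$) & $f_0'=f_0''=0\ne f_0'''$ at a point & $n^{-4/7}$\\
Regular mode ($\gamma=2$) & normal, logistic & $n^{-3/5}$\\
$|f_0'|/f_0^2$ bounded below & Laplace, exponential & $(\log n/n)^{2/3}$\\
\bottomrule
\end{tabular}
\end{table}

Consider, for instance, alternatives of size $\delta_n$ near the normal distribution, with $n^{-3/5}\ll\delta_n\ll n^{-1/2}$. The power of Algorithm 1 tends to one. By Theorem \ref{th:rates}(4), the power of the dip test tends to zero, as does that of any test comparing $d_k(F_n)$ with a fixed multiple of $n^{-1/2}$. By the lower bound, the asymptotically calibrated tests cannot improve on the order $n^{-3/5}$.

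The exponents in Table \ref{tab:rates} are familiar as orders of fluctuation under particular null distributions (Kiefer and Wolfowitz, 1976; Cheng and Hall, 1998, 1999). Here they appear as detection boundaries, all reached by one test of guaranteed level.

\section{Discussion}\label{sec:5}

We have shown that a constrained bootstrap, conditioned on the constrained estimator, solves the calibration problem in the following sense. It keeps its level over all distributions with at most $k$ modes, and no test has a better local detection rate at any null density.

The results have limits. Optimality holds up to constants, and those in our proofs are large. At smooth null densities the rejection probability may stay below $\alpha$, so an asymptotically calibrated test can be more powerful there at the same rate. Alternatives are measured in Kolmogorov distance, and very narrow spikes of small probability are better found by multiscale methods. We report no simulations and have not studied the cost of the maximization in Step 4 for large $k$.

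The proof of the level uses only a lattice property of $\mathcal P_N$ and the monotonicity of a likelihood ratio. It would be interesting to find a substitute for this structure under other constraints, such as log-concavity or an increasing hazard rate.

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep1pt}
\item Ameijeiras-Alonso, J., Crujeiras, R.M. and Rodr\'iguez-Casal, A. (2019). Mode testing, critical bandwidth and excess mass. \emph{TEST} 28, 900--919.
\item Balabdaoui, F. and Pitman, J. (2011). The distribution of the maximal difference between a Brownian bridge and its concave majorant. \emph{Bernoulli} 17, 466--483.
\item Balakrishnan, S. and Wasserman, L. (2019). Hypothesis testing for densities and high-dimensional multinomials: sharp local minimax rates. \emph{Ann. Statist.} 47, 1893--1927.
\item Birg\'e, L. (1989). The Grenander estimator: a nonasymptotic approach. \emph{Ann. Statist.} 17, 1532--1549.
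\item Cheng, M.-Y. and Hall, P. (1998). Calibrating the excess mass and dip tests of modality. \emph{J. R. Stat. Soc. B} 60, 579--589.
\item Cheng, M.-Y. and Hall, P. (1999). Mode testing in difficult cases. \emph{Ann. Statist.} 27, 1294--1315.
\item Cox, G. and Shi, X. (2023). Simple adaptive size-exact testing for full-vector and subvector inference in moment inequality models. \emph{Rev. Econ. Stud.} 90, 201--228.
\item Davies, P.L. and Kovac, A. (2004). Densities, spectral densities and modality. \emph{Ann. Statist.} 32, 1093--1136.
\item Dette, H., M\"ollenhoff, K., Volgushev, S. and Bretz, F. (2018). Equivalence of regression curves. \emph{J. Amer. Statist. Assoc.} 113, 711--729.
\item Donoho, D.L. (1988). One-sided inference about functionals of a density. \emph{Ann. Statist.} 16, 1390--1420.
\item D\"umbgen, L. and Walther, G. (2008). Multiscale inference about a density. \emph{Ann. Statist.} 36, 1758--1785.
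\item Fang, Z. (2019). Refinements of the Kiefer--Wolfowitz theorem and a test of concavity. arXiv:1906.10305.
\item Grenander, U. (1956). On the theory of mortality measurement, Part II. \emph{Skand. Aktuarietidskr.} 39, 125--153.
\item Groeneboom, P. (1983). The concave majorant of Brownian motion. \emph{Ann. Probab.} 11, 1016--1027.
\item Hall, P. and York, M. (2001). On the calibration of Silverman's test for multimodality. \emph{Statist. Sinica} 11, 515--536.
\item Hartigan, J.A. and Hartigan, P.M. (1985). The dip test of unimodality. \emph{Ann. Statist.} 13, 70--84.
\item Karlin, S. and Rinott, Y. (1980). Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 467--498.
\item Kiefer, J. and Wolfowitz, J. (1976). Asymptotically minimax estimation of concave and convex distribution functions. \emph{Z. Wahrsch. Verw. Gebiete} 34, 73--85.
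\item Kotekal, S., Chhor, J. and Gao, C. (2024). Locally sharp goodness-of-fit testing in sup norm for high-dimensional counts. Preprint.
\item Kuiper, N.H. (1960). Tests concerning random points on a circle. \emph{Indag. Math.} 22, 38--47.
\item Lange, Z.K., Farhadizadeh, M., Dette, H. and Binder, N. (2025). Testing similarity of competing risks models by comparing transition probabilities. arXiv:2512.00583.
\item Massart, P. (1990). The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality. \emph{Ann. Probab.} 18, 1269--1283.
\item M\"uller, D.W. and Sawitzki, G. (1991). Excess mass estimates and tests for multimodality. \emph{J. Amer. Statist. Assoc.} 86, 738--746.
\item Sen, B., Banerjee, M. and Woodroofe, M. (2010). Inconsistency of bootstrap: the Grenander estimator. \emph{Ann. Statist.} 38, 1953--1977.
\item Silverman, B.W. (1981). Using kernel density estimates to investigate multimodality. \emph{J. R. Stat. Soc. B} 43, 97--99.
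\item Spitzer, F. (1956). A combinatorial lemma and its application to probability theory. \emph{Trans. Amer. Math. Soc.} 82, 323--339.
\item Wang, H. and Ramdas, A. (2026). E-values and sequential power-one tests for monotonicity and unimodality. arXiv:2604.20612.
\item Wollan, P.C. and Dykstra, R.L. (1986). Conditional tests with an order restriction as a null hypothesis. In \emph{Advances in Order Restricted Statistical Inference}. Springer.
\end{list}}

\clearpage
\section*{Supplementary Material}
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thetheorem}{S\arabic{theorem}}
\renewcommand{\thelemma}{S\arabic{lemma}}
\renewcommand{\theHsection}{supp.\arabic{section}}
\renewcommand{\theHequation}{supp.\arabic{equation}}

We use three published inequalities.
\begin{itemize}
\item The FKG inequality in the form of Karlin and Rinott (1980). Suppose a probability density $p$ on $\R^d$ satisfies $p(u\vee v)p(u\wedge v)\ge p(u)p(v)$ for all $u,v$. Then any two bounded, coordinatewise nondecreasing functions have nonnegative covariance under $p$.
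\item Bernstein's inequality. If $N$ is binomial with mean $\mu$, then $\Pb(|N-\mu|>x)\le2\exp\{-x^2/(2\mu+2x/3)\}$ for $x>0$.
\item The inequality $\Pb(\sup_{0\le u\le1}|U_N(u)-u|\ge z)\le2e^{-2Nz^2}$ for $z>0$ (Massart, 1990).
\end{itemize}
The last inequality and a union bound give, for $x>0$ and $\hat d_\theta>0$,
\begin{equation}\label{eq:tail}
\Pb(W_N\ge x)\le2\exp\Big(-\frac{x^2}{2N}\Big),\qquad
p_\theta\le2\sum_B\exp\Big(-\frac{n^2\hat d_\theta^{\,2}}{2N_B}\Big).
\end{equation}

\section{Level of the Mode Test}

\begin{theorem}\label{th:level}
Let $k,n\ge1$ and $\alpha\in(0,1)$.
\begin{itemize}
\item[(1)] If $F\in\U(\theta)$, then almost surely $\Pb_F(\hat d_\theta\ge x\mid\hat F_\theta)\le\Pb^*(\hat d^*_\theta\ge x)$ for all $x$.
\item[(2)] If $F\in\U_k$, then $\Pb_F(p^{(k)}\le\alpha)\le\alpha$.
\item[(3)] There is an $F\in\U_k$ with $\Pb_F(p^{(k)}\le\alpha)\to\alpha$ as $n\to\infty$.
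\end{itemize}
\end{theorem}

\begin{proof}
(1) Condition first on the numbers of observations in the pieces and at the candidate modes. The subsamples in different pieces are then independent. Within a piece, the distances to its mode form an i.i.d.\ sample from a nonincreasing density $h$ on $(0,\infty)$. Their order statistics $y_1<\dots<y_r$ have density $r!\prod_ih(y_i)$. Put $y_0=0$. Almost surely no three of the points $(y_i,i)$ are collinear.

The concave majorant of these points has its vertices exactly at the indices $0=i_0<\dots<i_s=r$ if and only if
\begin{itemize}
\item[(a)] the slopes $(i_l-i_{l-1})/(y_{i_l}-y_{i_{l-1}})$ decrease strictly in $l$, and
\item[(b)] for each $l$, the relative positions of the points strictly between $y_{i_{l-1}}$ and $y_{i_l}$ belong to $\mathcal P_N$, where $N=i_l-i_{l-1}$.
\end{itemize}
Condition (a) involves only the vertices. Knowing $\hat F_\theta$ is the same as knowing the counts and the vertices in all pieces. Given $\hat F_\theta$, the blocks are therefore independent, and the relative positions in block $l$ have a density on $\mathcal P_N$ proportional to
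\[
w(u)=\prod_{i=1}^{N-1}h\big(y_{i_{l-1}}+u_i(y_{i_l}-y_{i_{l-1}})\big).
\]

The function $w$ is coordinatewise nonincreasing, and it is bounded on $\mathcal P_N$ because $u_i>1/N$. The function $G_N$ is coordinatewise nondecreasing. The set $\mathcal P_N$ is closed under coordinatewise maxima and minima, so the FKG inequality applies to the uniform distribution on it. Writing $\mathbb E_0$ for expectation under that distribution, we obtain
\[
\Pb_F(G_N\ge x\mid\hat F_\theta)=\frac{\mathbb E_0[w\,1\{G_N\ge x\}]}{\mathbb E_0[w]}\le\mathbb E_0[1\{G_N\ge x\}]=1-\Psi_N(x).
\]
Equality holds if $w$ is constant, and trivially if $N=1$. Since $n\hat d_\theta$ is the maximum of \eqref{eq:gap} over the blocks, conditional independence proves (1).

(2) Choose $\theta$ with $F\in\U(\theta)$. Put $\pi(x)=\Pb^*(\hat d^*_\theta\ge x)$, which depends on the data only through $\hat F_\theta$. The set $\mathcal R=\{x:\pi(x)\le\alpha\}$ is an upper half-line. Hence (1) gives
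\[
\Pb_F(p_\theta\le\alpha\mid\hat F_\theta)=\sup_{x\in\mathcal R}\Pb_F(\hat d_\theta\ge x\mid\hat F_\theta)\le\alpha .
\]
The claim follows from $p^{(k)}\ge p_\theta$.

(3) Let $F$ put mass $1/(2k)$ on each of $-k+1,\dots,0$ and spread the remaining mass uniformly on $(0,1)$. With probability tending to one, each atom has empirical mass at least $1/(4k)$. Suppose this event occurs and some atom is not a candidate mode of $\theta$. Then $\hat F_\theta$ is continuous at that atom, so $\hat d_\theta\ge1/(8k)$. By \eqref{eq:tail}, $p_\theta\le2n\exp\{-n/(128k^2)\}$, which is below $\alpha$ for large $n$.

All remaining $\theta$ have the $k$ atoms as their candidate modes. They satisfy $F\in\U(\theta)$ and share the same blocks and the same p-value. For them $w$ is constant, so equality holds in (1). The common p-value is therefore conditionally uniform as soon as some block contains two observations. Given $r$ observations in $(0,1)$, this fails only if their $r$ spacings, starting from $0$, are increasing. That has probability $1/r!$, and $r\to\infty$ in probability.
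\end{proof}

\section{Power of the Mode Test and Its Optimality}

\begin{theorem}\label{th:power}
Let $\alpha,\beta\in(0,1)$, and let $k\ge1$ and $L\ge3$ be integers. Put
\[
K=2k+1,\qquad C_0=10368K^2L^3,\qquad \nu=\lceil\max(8/\alpha,16/\beta)\rceil,\qquad C=\nu C_0 .
\]
Let $F_0\in\U_k$ have a density and write $\rho=\rho_n(F_0)$.
\begin{itemize}
\item[(1)] If $\delta>C\rho$, then $\Pb_F(p^{(k)}\le\alpha)\ge1-\beta$ for all $F\in\A(F_0,\delta)$.
\item[(2)] Let $n\ge2$, $n\rho\ge48(k+1)\log n$ and $0<\delta\le\rho/(144(k+1)^2)$. For every test $\varphi$ with $\mathbb E_{F_0}\varphi\le\alpha$ there is an $F\in\A(F_0,\delta)$ with
\[
\mathbb E_F\varphi\le\alpha+9(k+1)\sqrt{\delta/\rho}.
\]
\item[(3)] Every continuous $F$ with $d_k(F)\ge Cn^{-1/2}$ satisfies $\Pb_F(p^{(k)}\le\alpha)\ge1-\beta$.
\end{itemize}
\end{theorem}

The proof rests on four lemmas.

\begin{lemma}\label{lem:S}
For $\delta,t>0$ and integers $a\ge1$,
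\[
S(\delta,at)\le\frac{S(\delta,t)}a,\qquad S(a\delta,at)\le S(\delta,t),\qquad
\lfloor1/\delta\rfloor e^{-t/\delta}\le S(\delta,t)\le\frac1{2t}.
\]
In particular $0<\rho_n(F_0)\le(2n)^{-1/2}$. Moreover, if $0<\ell_j\le\ell$ and $\sum_j\ell_j\le1$, then
\begin{equation}\label{eq:small}
\sum_je^{-t/\ell_j}\le t^{-1}e^{-t/(2\ell)}.
\end{equation}
\end{lemma}

\begin{proof}
For the first inequality, split each interval of a family into $a$ parts of equal probability. For the second, split each $a\delta$-flat interval into $a$ parts that are $\delta$-flat, and keep the most probable part. Every interval of probability at most $\delta$ is $\delta$-flat with $\lambda=0$, which gives the lower bound on $S$. The upper bound follows from $e^{-x}\le1/(2x)$. The same inequality gives $e^{-t/\ell_j}\le e^{-t/(2\ell)}\ell_j/t$, and hence \eqref{eq:small}.
\end{proof}

A \emph{pattern} consists of disjoint, nonempty, bounded open intervals $J_0,\dots,J_{2k}$, ordered from left to right, and levels $\lambda_0,\dots,\lambda_{2k}\ge0$ with $\lambda_i\le\min(\lambda_{i-1},\lambda_{i+1})$ for odd $i$.

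\begin{lemma}\label{lem:pattern}
For every pattern and every $H\in\U_k$ there is an $i$ with $(-1)^i(H(J_i)-\lambda_i|J_i|)\le0$.
\end{lemma}

\begin{proof}
Let $H\in\U(\theta)$. Let $h$ be the density of its continuous part, chosen monotone on the pieces, with $h(m_l)=\infty$ and $h(a_l)=0$. On each of the at most $k$ intervals $(a_{l-1},a_l]\cap\R$, the function $h$ is first nondecreasing and then nonincreasing.

If the claim fails, there are points $x_i\in J_i$ with $h(x_i)>\lambda_i$ for even $i$ and $h(x_i)<\lambda_i$ for odd $i$. Two consecutive ones among the $k+1$ points $x_0,x_2,\dots,x_{2k}$ lie in the same interval $(a_{l-1},a_l]$. At the odd-numbered point between them, $h$ is smaller than at both. This is a contradiction.
\end{proof}

The converse uses the taut string, for which see Davies and Kovac (2004).

\begin{lemma}\label{lem:string}
Let $F$ be continuous with $d_k(F)\ge\delta>0$. Then $\delta\le1/2$, and there is a pattern such that for every $i$
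\[
F(J_i)-\lambda_i|J_i|=(-1)^i\delta,\qquad \big|F(J)-\lambda_i|J|\big|\le2\delta\ \text{ for all intervals }J\subset J_i .
\]
\end{lemma}

\begin{proof}
Comparison with the point mass at a median gives $\delta\le1/2$. Choose an integer $M>2/\delta$ and points $x_1<\dots<x_{M-1}$ with $F(x_l)=l/M$. Let $(g_l)$ minimize
\[
\sum_{l=1}^{M-2}\frac{(g_{l+1}-g_l)^2}{x_{l+1}-x_l}\qquad\text{subject to}\qquad|g_l-F(x_l)|\le\delta/2 .
\]
Let $g$ interpolate these values linearly and be constant to the left of $x_1$ and to the right of $x_{M-1}$. Then $\|g-F\|\le\delta/2+1/M<\delta\le1/2$, so $g$ is not constant.

The derivative of the criterion with respect to $g_l$ is $2\{g'(x_l-)-g'(x_l+)\}$. Hence $g=F+\delta/2$ wherever the step function $g'$ jumps up, and $g=F-\delta/2$ wherever it jumps down. Consider a bounded maximal open interval $J$ on which $g'$ equals a constant $\lambda$. If both neighboring values are smaller, we call $J$ a peak, and then $F(J)-\lambda|J|=\delta$. If both are larger, we call $J$ a trough, and then $F(J)-\lambda|J|=-\delta$.

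In particular every trough has $\lambda>0$. So $g'$ is positive on an interval $(a,b)$ and zero outside it, and
\[
0<F(a)+\delta/2=g(a)<g(b)=F(b)-\delta/2<1 .
\]
Replace the constant ends of $g$ by linear ramps down to $0$ and up to $1$, with a slope smaller than all positive values of $g'$. This yields a distribution function $H$ whose density has the same peaks as $g'$. To the left of $a$, both $H$ and $F$ take values in $[0,g(a)]$, and $g(a)\le\|g-F\|$. The right end is symmetric. Thus $\|H-F\|<\delta$, and so $H\notin\U_k$.

Hence $g'$ has at least $k+1$ peaks. The first $k+1$ peaks and the troughs between them form the pattern. The bound on subintervals follows from $\|g-F\|<\delta$.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $F$ be continuous, let $I$ be an interval with $F(I)=q$, and let $z>0$. Then
\[
\Pb_F\Big(\sup_{J\subset I}|F_n(J)-F(J)|>z\Big)\le4\exp\Big(-\frac{nz^2}{8(q+z)}\Big).
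\]
\end{lemma}

\begin{proof}
We may assume $q>0$. Let $N=nF_n(I)$. The supremum is at most $|N/n-q|+W/n$, where $W=\sup_{J\subset I}|nF_n(J)-NF(J)/q|$. Given $N\ge1$, the variable $W$ is distributed as $W_N$, and $W=0$ if $N=0$. Apply Bernstein's inequality to the event $|N-nq|>nz/2$. On its complement $N\le n(q+z)$, and we apply \eqref{eq:tail} with $x=nz/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:power}]
(1) Fix $F\in\A(F_0,\delta)$. Put $t=n\delta^2/C_0$ and $\delta'=\delta/C>\rho$. Since $t=C\nu n\delta'^2$, Lemma \ref{lem:S} gives
\[
S(\delta,t)\le S(\delta',\nu n\delta'^2)\le S(\delta',n\delta'^2)/\nu\le1/\nu .
\]

\emph{Step 1: a partition.} Partition $\R$ into $\delta$-flat intervals $I_1,\dots,I_r$, called cells, with $r$ minimal. A finite partition exists because intervals of probability at most $\delta$ are $\delta$-flat. By minimality, the union of two adjacent cells is not $\delta$-flat. It therefore has $F_0$-probability above $\delta$, and so $r\le2\lfloor1/\delta\rfloor+1\le3\lfloor1/\delta\rfloor$. With $\mu_j=\max(F_0(I_j),\delta)$, Lemma \ref{lem:S} yields
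\begin{equation}\label{eq:sum}
\sum_je^{-t/\mu_j}\le S(\delta,t)+re^{-t/\delta}\le4S(\delta,t)\le4/\nu .
\end{equation}
As $\nu\ge16$, it follows that $\mu_j\le t$ for all $j$.

Let a bounded interval $I$ meet $s$ cells, and let $\lambda\ge0$. Then $I$ contains at least $(s-3)/2$ disjoint pairs of adjacent cells, so $\int_I|f_0-\lambda|\ge(s-3)\delta/2$. Up to a null set, $\{f_0>\lambda\}$ is a union of at most $k$ intervals. Hence $I$ splits into at most $K$ intervals on each of which $f_0-\lambda$ does not change sign. Therefore
\begin{equation}\label{eq:count}
s\le3+\frac{2K}{\delta}\sup_{J\subset I}\big|F_0(J)-\lambda|J|\big| .
\end{equation}

\emph{Step 2: a likely event.} Put $\eta=1/(18KL)$. Let $E$ be the event that $|F_n(J)-F(J)|\le\eta\delta$ for every interval $J$ contained in a cell. All intervals satisfy $|F(J)-F_0(J)|\le2L\delta$, so $F(I_j)+\eta\delta\le4L\mu_j$. Since $C_0=32L/\eta^2$, Lemma \ref{lem:noise} and \eqref{eq:sum} give
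\[
\Pb_F(E^c)\le4\sum_je^{-t/\mu_j}\le16/\nu\le\beta .
\]
On $E$ we have $F_n(I_j)\le4L\mu_j$, and $|F_n(J)-F(J)|\le s\eta\delta$ for every interval $J$ meeting at most $s$ cells. It remains to show that on $E$ we have $p_\theta\le\alpha$ for every $\theta\in\Theta_k$.

\emph{Step 3: the statistic is large.} Take the pattern of Lemma \ref{lem:string}. By \eqref{eq:count}, each $J_i$ meets at most $3+2K(2+2L)\le9KL$ cells. So $|F_n(J_i)-F(J_i)|\le\delta/2$, and
\[
(-1)^i(F_n(J_i)-\lambda_i|J_i|)\ge\delta/2\qquad\text{for all }i .
\]
By Lemma \ref{lem:pattern} with $H=\hat F_\theta$, some $i$ satisfies $|F_n(J_i)-\hat F_\theta(J_i)|\ge\delta/2$. Thus $\hat d_\theta\ge\delta/4$.

\emph{Step 4: the blocks are small.} Let a block $B$ with slope $\lambda$ meet $s$ cells. Every interval $J\subset B$ satisfies $|F_n(J)-\lambda|J||\le2\hat d_\theta$. Hence \eqref{eq:count} gives
\[
s\le3+2K\big(2\hat d_\theta/\delta+s\eta+2L\big).
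\]
Using $2K\eta\le1/2$ and then Step 3, we get
\[
s\le8K\hat d_\theta/\delta+10KL\le48KL\,\hat d_\theta/\delta .
\]
Assign $B$ to a cell that contains the largest number of its observations, and write this number as $4Ln\,y_B$. Then $N_B\le4Ln\,y_Bs$, so
\[
\frac{n^2\hat d_\theta^{\,2}}{2N_B}\ge\frac{n\hat d_\theta\,\delta}{384KL^2y_B}\ge\frac{n\delta^2}{1536KL^2y_B}\ge\frac t{y_B}.
\]

\emph{Step 5: the p-value.} The blocks are disjoint, so the values $y_B$ of the blocks assigned to $I_j$ sum to at most $\mu_j$. The function $y\mapsto y^{-1}e^{-t/y}$ increases on $(0,t]$, and $\mu_j\le t$. The sum of $e^{-t/y_B}$ over these blocks is therefore at most $e^{-t/\mu_j}$. By \eqref{eq:tail} and \eqref{eq:sum},
\[
p_\theta\le2\sum_je^{-t/\mu_j}\le8/\nu\le\alpha .
\]

(2) Choose $\delta_1\in(\rho/2,\rho]$ with $S(\delta_1,n\delta_1^2)>1$. Take disjoint $\delta_1$-flat intervals $I_j$ with probabilities $\ell_j>0$ such that $\sum_je^{-x_j}>1$, where $x_j=n\delta_1^2/\ell_j$. We have $n\delta_1\ge24(k+1)\log n$. By \eqref{eq:small}, the intervals with $\ell_j\le12(k+1)\delta_1$ contribute at most
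\[
(n\delta_1^2)^{-1}\exp\Big(-\frac{n\delta_1}{24(k+1)}\Big)\le(n\delta_1)^{-2}\le\frac12 .
\]
Discard them. The remaining intervals satisfy $Z:=\sum_je^{-x_j}>1/2$.

Split $I_j$ into $\lceil\delta_1/\delta\rceil\le2\delta_1/\delta$ parts that are $\delta$-flat. The most probable part $I_j'$ has probability
\[
\ell_j'\ge\frac{\ell_j\delta}{2\delta_1}\ge6(k+1)\delta .
\]
Since $\ell_j'>\delta$, the level $\lambda$ at which $I_j'$ is flat is positive, and $I_j'$ is bounded.

Divide $I_j'$, up to endpoints, into consecutive open intervals $J_0,\dots,J_{2k+1}$ of equal probability. Let $\psi_j$ equal $(-1)^i$ on $J_i$ and zero elsewhere. Let $F^{(j)}$ have the density
\[
f_0(1+\varepsilon_j\psi_j),\qquad\varepsilon_j=6(k+1)\delta/\ell_j'\le1 .
\]
Then $F^{(j)}(J_i)=F_0(J_i)+(-1)^i3\delta$ and $\|F^{(j)}-F_0\|=3\delta$. By flatness, $(-1)^i(F^{(j)}(J_i)-\lambda|J_i|)\ge2\delta$. Lemma \ref{lem:pattern}, with all levels equal to $\lambda$, gives $d_k(F^{(j)})\ge\delta$. Hence $F^{(j)}\in\A(F_0,\delta)$.

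Let $\Lambda_j$ be the likelihood ratio of the sample under $F^{(j)}$ with respect to $F_0$. Put $\pi_j=e^{-x_j}/Z$ and $\Lambda=\sum_j\pi_j\Lambda_j$. The $\psi_j$ are centered and have disjoint supports, so the $\Lambda_j$ are uncorrelated under $F_0$. Their variances are $(1+\varepsilon_j^2\ell_j')^n-1$, and
\[
n\varepsilon_j^2\ell_j'\le\zeta x_j,\qquad\text{where}\quad\zeta=144(k+1)^2\delta/\rho\le1 .
\]
By convexity $e^{\zeta x}-1\le\zeta e^x$. Therefore
\[
\operatorname{Var}_{F_0}\Lambda\le\sum_j\pi_j^2(e^{\zeta x_j}-1)\le\zeta/Z\le2\zeta .
\]
A test has variance at most $1/4$, so the Cauchy--Schwarz inequality gives
\[
\sum_j\pi_j\mathbb E_{F^{(j)}}\varphi=\mathbb E_{F_0}\varphi+\operatorname{Cov}_{F_0}(\varphi,\Lambda)\le\alpha+\sqrt{\zeta/2}\le\alpha+9(k+1)\sqrt{\delta/\rho}.
\]
At least one $F^{(j)}$ thus satisfies the claim.

(3) Put $\delta=d_k(F)$ and choose $H\in\U_k$ with $\|F-H\|<2\delta$. Spread each atom of $H$ uniformly over a short interval immediately to its right. As $F$ is continuous, this gives an $F_0\in\U_k$ with a density and $\|F-F_0\|\le3\delta$. By Lemma \ref{lem:S}, $\delta>C\rho_n(F_0)$, and (1) applies.
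\end{proof}

\section{Evaluation of the Detection Rate}

Let $\gamma\ge1$. We say that $f_0$ has \emph{order $\gamma$} if the following conditions hold.
\begin{itemize}
\item The density is positive and continuous on an open interval and vanishes outside it.
\item There are $\kappa>0$ and a finite nonempty set $\mathcal Z\subset(0,1)$ such that $g=f_0\circ F_0^{-1}$ is continuously differentiable on $(0,1)\setminus\mathcal Z$ and satisfies there
\[
|g'(u)|/g(u)\ge\kappa\operatorname{dist}(u,\mathcal Z)^{\gamma-1}.
\]
\item If $\gamma>1$, then $|g(u)-g(z)|=O(|u-z|^\gamma)$ as $u\to z$ for some $z\in\mathcal Z$.
\end{itemize}
Since $g'/g=(f_0'/f_0^2)\circ F_0^{-1}$, these conditions can be checked directly for the examples in Table \ref{tab:rates}.

\begin{theorem}\label{th:rates}
Let $F_0\in\U_k$ have a density $f_0$. The following statements hold as $n\to\infty$, with constants depending on $F_0$.
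\begin{itemize}
\item[(1)] $(\log n/n)^{2/3}\lesssim\rho_n(F_0)\le n^{-1/2}$.
\item[(2)] If $f_0$ is a positive constant on some interval, then $\rho_n(F_0)\asymp n^{-1/2}$.
\item[(3)] If $f_0$ has order $\gamma>1$, then $\rho_n(F_0)\asymp n^{-(\gamma+1)/(2\gamma+1)}$. If it has order $1$, then $\rho_n(F_0)\asymp(\log n/n)^{2/3}$.
\item[(4)] If $f_0$ has some order $\gamma\ge1$ and $\delta_n=o(n^{-1/2})$, then for each $x>0$ we have $\Pb_F(d_k(F_n)>xn^{-1/2})\to0$ uniformly in $F\in\A(F_0,\delta_n)$.
\end{itemize}
\end{theorem}

\begin{proof}
In this proof $c$ and $C$ denote positive constants that depend on $F_0$ and may change from line to line.

(1) The upper bound is in Lemma \ref{lem:S}. Choose a compact interval on which $f_0$ is monotone and bounded away from zero and infinity. Divide it into $r$ parts of equal length. On at least half of them $f_0$ varies by at most $C/r$. These parts are $Cr^{-2}$-flat and have probability at least $c/r$. Taking $r$ of order $\delta^{-1/2}$ gives, for small $\delta$,
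\[
S(\delta,n\delta^2)\ge c\,\delta^{-1/2}\exp(-Cn\delta^{3/2}).
\]
This tends to infinity if $\delta$ is a sufficiently small multiple of $(\log n/n)^{2/3}$.

(2) If some $\delta$-flat interval has probability $q$, halving it gives
\begin{equation}\label{eq:halves}
S(\delta,n\delta^2)\ge2\exp(-2n\delta^2/q).
\end{equation}
Here $q$ can be chosen independently of $\delta$, and the claim follows.

(3) For $\gamma=1$ the lower bound is (1). For $\gamma>1$, an interval of probability $c\,\delta^{1/(\gamma+1)}$ around $F_0^{-1}(z)$ is $\delta$-flat at the level $g(z)$. The lower bound then follows from \eqref{eq:halves}.

For the upper bounds, let $I$ be $\delta$-flat at the level $\lambda$. Let $I'$ be its image under $F_0$, an interval of length $\ell=F_0(I)>0$. Then $\int_{I'}|1-\lambda/g(u)|\,du\le\delta$.

Put $s=\sup_{u\in I'}\operatorname{dist}(u,\mathcal Z)$. As $\mathcal Z$ is finite, $s\ge c\ell$. So $I'$ has a subinterval of length at least $\min(\ell,s/2)\ge c\ell$ on which $\operatorname{dist}(u,\mathcal Z)\ge s/2$. There $\log g$ is monotone, with slope at least $\kappa(s/2)^{\gamma-1}$ in absolute value. Whatever the value of $\lambda$, it follows that $|1-\lambda/g|\ge c\ell s^{\gamma-1}$ on at least half of this subinterval. Hence $\ell^2s^{\gamma-1}\le C\delta$. With $\tau=\delta^{1/(\gamma+1)}$, this gives
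\begin{equation}\label{eq:mass}
\ell\le C\tau\min\Big\{1,\Big(\frac{\tau}{\operatorname{dist}(u,\mathcal Z)}\Big)^{(\gamma-1)/2}\Big\}\qquad\text{for all }u\in I'\setminus\mathcal Z .
\end{equation}

Let $\gamma>1$, and choose an integer $r$ with $(\gamma-1)(r-1)>2$. For disjoint $\delta$-flat intervals with probabilities $\ell_j$, the bound \eqref{eq:mass} yields
\[
\sum_j\ell_j^r=\sum_j\int_{I_j'}\ell_j^{r-1}\,du\le C\tau^r .
\]
Since $e^{-x}\le r!\,x^{-r}$, we get $S(\delta,n\delta^2)\le C(\tau/(n\delta^2))^r$. This is at most $1$ for all $\delta\ge Cn^{-(\gamma+1)/(2\gamma+1)}$.

For $\gamma=1$, \eqref{eq:mass} and \eqref{eq:small} give $S(\delta,n\delta^2)\le(n\delta^2)^{-1}\exp(-cn\delta^{3/2})$. This is at most $1$ for all $\delta\ge C(\log n/n)^{2/3}$.

(4) All stochastic orders below are uniform in $F$, because $F_n$ is distributed as $U_n\circ F$. Let $\tilde F$ be a continuous distribution function with $\|\tilde F-F_n\|\le1/n$. If $d_k(F_n)>xn^{-1/2}$ and $n$ is large, Lemma \ref{lem:string} applies to $\tilde F$ with $\delta=xn^{-1/2}/2$.

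We have $\|\tilde F-F_0\|=O_\Pb(n^{-1/2})$, and $f_0-\lambda_i$ changes sign at most $2k$ times. So the intervals $J_i$ of the pattern are $O_\Pb(n^{-1/2})$-flat. By \eqref{eq:mass}, their probabilities under $F_0$, and hence under $F$, are $o_\Pb(1)$. Asymptotic equicontinuity of the uniform empirical process and $\|F-F_0\|=o(n^{-1/2})$ then give
\[
\max_i|\tilde F(J_i)-F_0(J_i)|=o_\Pb(n^{-1/2}).
\]
By Lemma \ref{lem:pattern} with $H=F_0$, however, this maximum is at least $xn^{-1/2}/2$. The probability that $d_k(F_n)>xn^{-1/2}$ therefore tends to zero.
\end{proof}

\end{document}
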